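\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\newcommand\C{\mathbb C}
\newcommand\PP{\mathbb P}
\newcommand\OO{\mathcal O}
\newcommand\cA{\mathcal A}
\newcommand\cH{\mathcal H}
\newcommand\cL{\mathcal L}
\newcommand\cP{\mathcal P}
\newcommand\m{\mathfrak m}
\newcommand\n{\mathfrak n}
\newcommand\Spec{\operatorname{Spec}}
\newcommand\Sym{\operatorname{Sym}}
\newcommand\Pic{\operatorname{Pic}}
\newcommand\Hom{\operatorname{Hom}}
\newcommand\Ext{\operatorname{Ext}}
\newcommand\End{\operatorname{End}}

\begin{document}

\title{Which schemes are Brill-Noether loci?}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that a complex scheme is isomorphic to the Brill-Noether
scheme $W^r_d(C)$ of a nonsingular curve if and only if it is a closed
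subscheme of an abelian variety. Any $r$ greater than the dimension can
be used. In particular, every finite scheme is the scheme of minimal
pencils on some curve. We also show that every singularity occurs on a
scheme of pencils $W^1_d(C)$.
\end{abstract}

\setcounter{section}{-1}
\thispagestyle{empty}
\baselineskip=15pt

\section{Introduction}

Let $C$ be a nonsingular connected projective curve over $\C$. The
{\em Brill-Noether scheme}
$$W^r_d(C)\subset\Pic^d(C)$$
is the determinantal locus of line bundles with at least $r+1$
independent sections \cite[Chapter IV]{ACGH}. For general $C$, it has
the expected dimension and is nonsingular away from $W^{r+1}_d(C)$.
Special curves behave differently. For example, a canonical curve of
genus 4 on a quadric cone has
$$W^1_3(C)\cong\Spec\C[t]/(t^2).$$

Which schemes arise as $W^r_d(C)$? There is one evident constraint,
since $\Pic^d(C)$ is isomorphic to an abelian variety. We will show
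there is no other. For every nonempty closed subscheme $X$ of an
abelian variety and every $r>\dim X$, we construct a curve $C$ and a
degree $d$ with
\begin{equation}\label{main}
W^r_d(C)\cong X,\qquad W^r_{d-1}(C)=\emptyset.
\end{equation}
This is Theorem \ref{global}. The isomorphism is with the whole
Brill-Noether scheme, nilpotents included. The bound on $r$ is optimal
for finite $X$, and cannot be lowered by more than 1 in any dimension.
The case $r=1$ says the pencils computing the gonality of a curve can
form an arbitrary finite scheme.

Locally there is no constraint at all. For each $r\ge1$, every
singularity of finite type over $\C$ occurs on some $W^r_d(C)$, up to
\'etale equivalence (Theorem \ref{local}).
\medskip

The closest earlier result is Vakil's Murphy's law
\cite[Theorem 1.1, M1c]{Vakil} for the spaces $\mathcal G^r_d$ of
{\em varying} curves with a linear series. Every singularity defined
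over $\mathbb Z$ occurs there for some $r$, up to smooth factors. His
theorem does not describe the fibres over the moduli space of curves,
and it has no analogue for pencils because $\mathcal G^1_d$ is
nonsingular \cite{AC}. For a fixed curve, our results allow $r=1$, need
no smooth factors, and include singularities with transcendental
moduli. Abelian varieties {\em contained} in $W^r_d(C)$ are studied in
\cite{DF,CMP}, with the aim of bounding their dimension. We obtain no
bound on $d$ or on the genus of $C$.

The curve will be a complete intersection in a scroll built from a
Fourier-Mukai transform of $\OO_X$. Bundles of this kind go back to
Mukai \cite{Mukai} and Raynaud \cite{Raynaud}; see also Hein
\cite{Hein}. To find all linear series on $C$, we use Bogomolov
instability in the manner of Reider and Lazarsfeld \cite{Laz}. The
scheme structure is then determined one small extension at a time.

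\section{Construction of the vector bundle}\label{Sbundle}

Let $B$ be a nonsingular connected projective curve of genus $g\ge2$,
and let $J=\Pic^0(B)$. Fix a Poincar\'e bundle $\cP$ on $B\times J$
which is trivial on $\{b_0\}\times J$ for some $b_0\in B$. We identify
points of $J$ with the corresponding line bundles. For a scheme $W$ or
a ring $R$ over $J$, we denote the pullback of $\cP$ by $\cP_W$ or
$\cP_R$.

Let $\eta\in J$. Near $\eta$, the cohomology of
$\cP\otimes K_B\otimes\eta^{-1}$ along $B$ is computed, compatibly with
base change, by a complex
\begin{equation}\label{complex}
\OO_J^{\oplus g}\xrightarrow{\ (z_1,\ldots,z_g)\ }\OO_J\,.
\end{equation}
The derivative of \eqref{complex} at $\eta$ is the Serre duality
pairing between $H^1(\OO_B)$ and $H^0(K_B)$. Hence the $z_i$ generate
the maximal ideal $\m_\eta$. Away from $\eta$ there is no $H^1$.

Let $W$ be a projective scheme with an ample line bundle $\cA$ and a
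morphism $\sigma\colon W\to J$. Let $p$ and $q$ be the projections of
$B\times W$ to $B$ and $W$. For $m\gg0$, the sheaf
$$V_W=p_*(\cP_W\otimes\cA^m)$$
is locally free, the higher direct images vanish, and
$p^*V_W\to\cP_W\otimes\cA^m$ is surjective. Define
$$U_W=V_W^*\,.$$
The surjection is contraction with a nowhere vanishing section
$$s\in H^0(B\times W,\ U_W\otimes\cP_W\otimes\cA^m).$$

By a {\em small extension} $R'\to R$ we mean a surjection of complete
Noetherian local $\C$-algebras with 1-dimensional kernel $\C\epsilon$.
The maximal ideal $\m'$ of $R'$ then annihilates $\epsilon$.

\begin{lemma}\label{FM}
The following hold for $m\gg0$.
\begin{enumerate}
\item[(i)] For every $\eta\in J$,
$$H^0(B,U_W\otimes\eta)^*\cong H^0(\sigma^{-1}(\eta),\cA^m).$$
\item[(ii)] Let $w\in W$ and $\eta=\sigma(w)$. Let $R'$ be a small
extension of $R=\widehat\OO_{W,w}$, and extend $\sigma$ to
$\Spec R'\to J$. Trivialise $\cA$ over $R$. If $s$ lifts to a section
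of $U_W\otimes\cP_{R'}$, then $\epsilon\notin\m_\eta R'$.
\end{enumerate}
\end{lemma}

\begin{proof}
Set
$$\cH^i_\eta=R^iq_*(\cP_W\otimes K_B\otimes\eta^{-1}),\qquad i=0,1.$$
These are the kernel and cokernel of the restriction to
$W\times\{\eta\}$ of a single map of vector bundles on $W\times J$. By
generic flatness and Noetherian induction they form bounded families.
So for $m\gg0$, independent of $\eta$, the sheaves
$\cH^i_\eta\otimes\cA^m$ are globally generated and have no higher
cohomology. Comparing the Leray spectral sequences of $p$ and $q$, we
find
\begin{equation}\label{leray}
H^i(B,V_W\otimes K_B\otimes\eta^{-1})=H^0(W,\cH^i_\eta\otimes\cA^m).
\end{equation}
By \eqref{complex}, $\cH^1_\eta$ is the structure sheaf of the fibre
$\sigma^{-1}(\eta)$. Part (i) follows by Serre duality.

For (ii), let $s'$ be a lift of $s$. Since $R$ is flat over $W$,
$$\cH^0_\eta\otimes R=H^0(\cP_R\otimes K_B\otimes\eta^{-1})
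=\Big\{a\in R^g:\sum a_iz_i=0\Big\}.$$
Under \eqref{leray}, a section $u$ of $V_W\otimes K_B\otimes\eta^{-1}$
gives the element $\langle u,s\rangle$ of this module. It lifts to the
section $\langle u,s'\rangle$ over $R'$. Such elements generate the
module, so {\em every} relation among the $z_i$ in $R$ lifts to a
relation in $R'$.

Suppose $\epsilon=\sum a'_iz_i$ with $a_i'\in R'$. The image of $a'$ in
$R^g$ is a relation, so it lifts to a relation $a''$. The entries of
$a'-a''$ are multiples of $\epsilon$, and $z_i\in\m'$. Therefore
$$\epsilon=\sum(a'_i-a''_i)z_i=0,$$
a contradiction.
\end{proof}

From now on, $X\subsetneq J$ is a nonempty closed subscheme and $\cA$
is the restriction of a theta divisor $\Theta$. We write $U=U_X$, and
take $m$ large enough that Lemma \ref{FM} holds both for $X\subset J$
and for the sum map $X\times X\to J$ with the ample bundle
$\cA\boxtimes\cA$. By part (i),
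\begin{equation}\label{h0}
h^0(U\otimes\eta)=\begin{cases}1&\eta\in X,\\0&\eta\notin X.\end{cases}
\end{equation}
For $x\in X$, a generator of $H^0(U\otimes x)$ is the nowhere vanishing
section $s_x$ obtained by restricting $s$.

\section{Semistability}

An {\em enlargement} of $U$ is a vector bundle $F$ containing $U$ as a
subbundle and satisfying
$$H^0\big(B,(F/U)\otimes\eta\big)=0\quad\text{for all }\eta\in J.$$
We allow $F=U$. For any enlargement, the map
\begin{equation}\label{enl}
H^i(U\otimes\eta)\to H^i(F\otimes\eta)
\end{equation}
is bijective for $i=0$ and injective for $i=1$.

If $X$ is finite, a composition series of $\OO_X$ filters $U$ by line
bundles of degree 0. So $U$ is already semistable of slope 0. In
general we have the following substitute.

\begin{lemma}\label{ss}
For $m\gg0$, the bundle $U$ has a semistable enlargement of slope
$g/m$.
\end{lemma}

\begin{proof}
For $m\gg0$, restriction $V_J\to V_X$ is surjective, so $U$ is a
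subbundle of $U_J$. The latter is Raynaud's bundle \cite{Raynaud}. We
recall why it is semistable and simple.

The Poincar\'e bundle gives the Abel-Jacobi embedding of $B$ in the
dual abelian variety $\widehat J$. The bundle $V_J$ is the restriction
to $B$ of the Fourier-Mukai transform $\widehat N$ of
$N=\OO(m\Theta)$. If $\phi\colon J\to\widehat J$ is the isogeny defined
by $N$, then
$$\phi^*\widehat N\cong H^0(N)\otimes N^{-1}$$
by \cite[Proposition 3.11]{Mukai}. Pulling back to the \'etale cover
$\phi^{-1}(B)$ shows that $U_J$ is semistable of rank $m^g$ and slope
$g/m$. The cover is connected because
$\pi_1(B)\to\pi_1(\widehat J\,)$ is onto. Hence $\End(V_J)$ and
$\End(\widehat N)$ are both the invariants of $\ker\phi$ in
$\End H^0(N)$. The Fourier-Mukai transform is an equivalence, so
$$\End(U_J)\cong\End(N)=\C.$$

Let $Q_0=U_J/U$. A map $Q_0\to U$ induces an endomorphism of $U_J$ with
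square zero. Therefore $\Hom(Q_0,U)=0$, and the spaces $\Ext^1(Q,U)$
form a vector bundle as $Q$ varies near $Q_0$. The stack of bundles of
given rank and degree is irreducible, and semistability is open. We can
thus deform $U_J$ to a semistable extension
$$0\to U\to F\to Q\to0$$
with $Q$ general. Let $n$ and $c$ be the rank and degree of $Q$.

The rank and Euler characteristic of $V_X$ are polynomials in $m$ of
degree at most $\dim X\le g-1$. So
$$n=m^g+O(m^{g-1}),\qquad c=O(m^{g-1}),$$
and $c<(n-1)(g-1)$ for $m\gg0$. A line subbundle of degree $b$ in a
general bundle satisfies $c-nb\ge(n-1)(g-1)$ by Lange \cite{Lange}.
Hence all line subbundles of $Q$ have negative degree, and $F$ is an
enlargement.
\end{proof}

\section{Construction of the curve}\label{Scurve}

Fix $r\ge1$ and an enlargement $F$ of $U$. Let
$$E=F^{\oplus(r+1)},\qquad \pi\colon Z=\PP(E)\to B,$$
with the convention $\pi_*\OO(1)=E$. The dimension $e$ of $Z$ is the
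rank of $E$. We exclude the case where $r=1$ and $X$ is a reduced
point. Then $e\ge3$ for $m\gg0$.

For $\eta\in J$, let
$$L_\eta=\OO(1)\otimes\pi^*\eta.$$
By \eqref{h0} and \eqref{enl}, $L_\eta$ has no sections if
$\eta\notin X$. If $x\in X$, then $H^0(L_x)$ has the basis
$s_0,\ldots,s_r$ obtained by placing $s_x$ in each summand of $E$. As
$s_x$ vanishes nowhere, the base scheme
$$\Gamma_x=\{s_0=\cdots=s_r=0\}\subset Z$$
is a projective subbundle of codimension $r+1$, possibly empty.

Choose a very ample divisor $H$ on $Z$, a closed subset
$\Gamma\subset Z$ of codimension at least 2, and a finite set $\Lambda$
of numerical divisor classes on $Z$ containing those of $\OO(1)$ and
$\OO(2)$. Cut $Z$ down to a curve,
$$Z=Z_e\supset Z_{e-1}\supset\cdots\supset Z_1,$$
where $Z_{i-1}$ is a very general member of $|k_iH|$ on $Z_i$, and each
$k_i$ is large compared with all previous choices. The $Z_i$ are
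nonsingular and connected, and $Z_1$ misses $\Gamma$. We write
$$T=Z_3,\qquad Y=Z_2,\qquad C=Z_1,\qquad k=k_2,\qquad
d=\deg L_\eta|_C\,.$$

\begin{lemma}\label{cut}
The construction has the following properties.
\begin{enumerate}
\item[(a)] The maps $\Pic(Z)\to\Pic(Y)$ and
$H^1(\OO_B)\to H^1(\OO_Y)$ are isomorphisms. The map
$\eta\mapsto L_\eta|_C$ is a closed immersion $J\to\Pic^d(C)$.
\item[(b)] If the class of $N\in\Pic(Z)$ lies in $\Lambda$, then
$H^j(Z,N)\to H^j(Z_i,N)$ is bijective for $j=0$ and injective for
$j=1$, for every $i$.
\item[(c)] Let $r\ge2$, and let $x\in X$ satisfy
$\Gamma_x\cap C=\emptyset$. If $f$ is the equation of $C$ in $Y$, then
$$H^0(Y,K_Y+C)=f\cdot H^0(K_Y)+\sum_{i=0}^r s_i\cdot H^0(K_Y+C-L_x).$$
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The Grothendieck-Lefschetz theorem gives $\Pic(Z)\cong\Pic(T)$. The
Noether-Lefschetz theorem gives $\Pic(T)\cong\Pic(Y)$ for very general
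$Y$ once $K_T+k_3H$ is globally generated \cite{RS}. By the Lefschetz
hyperplane theorem, $H^1(\OO_Z)\cong H^1(\OO_Y)$, and
$H_1(C,\mathbb Z)$ surjects onto $H_1(Z,\mathbb Z)=H_1(B,\mathbb Z)$.
So $J\to\Pic^0(C)$ is an injective homomorphism, hence a closed
immersion.

(b) For large $k_i$, the divisor $k_iH-N$ is ample for all such $N$. By
Kodaira vanishing, $N-k_iH$ has no $H^0$ or $H^1$ on $Z_i$ for $i\ge2$.

(c) Containing a given positive dimensional variety imposes at least
$k_i+1$ conditions on $|k_iH|$. So if $k_i>\dim X$, the general
$Z_{i-1}$ contains no positive dimensional component of any
$\Gamma_x\cap Z_i$. Since $\Gamma_x$ has codimension at least 3, the
schemes $\Gamma_x\cap T$ are finite for all $x\in X$. Their lengths are
bounded independently of $k_3$. For large $k_3$, the sections of
$K_Y=(K_T+k_3H)|_Y$ therefore surject onto the sections over
$\Gamma_x\cap Y$.

The function $f$ is invertible along $\Gamma_x\cap Y$. Hence every
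section of $K_Y+C$ is congruent, modulo $f\cdot H^0(K_Y)$, to a section
vanishing on $\Gamma_x\cap Y$. The ideal of this scheme is the image of
$$(s_0,\ldots,s_r)\colon(L_x^{-1})^{\oplus(r+1)}\to\OO_Y.$$
The kernels form a bounded family. For large $k$, their twists by
$K_Y+C$ have no $H^1$, and (c) follows.
\end{proof}

We recall the local equations of $W^r_d(C)$ at a line bundle $L$ with
exactly $r+1$ sections. Near $L$, the cohomology of the universal
bundle is computed by a matrix
$$\OO^{\oplus(r+1)}\to\OO^{\oplus h^1(L)}$$
vanishing at $L$, and $W^r_d(C)$ is cut out by its entries. So a
deformation of $L$ over a local ring lies in $W^r_d(C)$ if and only if
all sections of $L$ lift. In that case, all sections over any quotient
ring lift as well.

By Lemma \ref{cut}(b), $h^0(C,L_x)=r+1$ for $x\in X$. The section $s$
lifts $s_0,\ldots,s_r$ over $\OO_{X,x}$. We thus obtain a closed
immersion
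\begin{equation}\label{incl}
X\hookrightarrow W^r_d(C).
\end{equation}

\section{Non-existence of further deformations}

We will show that \eqref{incl} is a local isomorphism. Pencils require
a condition on the embedding of $X$. A closed subscheme $X$ of an
abelian variety is {\em curved} at $x$ if the fibre $\Phi$ of the sum
map on $X\times X$ over $2x$ is supported at $(x,x)$, and the maximal
ideal of $\OO_\Phi$ has square zero.

\begin{prop}\label{inf}
Let $x\in X$ satisfy $\Gamma_x\cap C=\emptyset$. If $r=1$, assume also
that $F=U$ and that $X$ is curved at $x$. Then \eqref{incl} is an
isomorphism near $x$.
\end{prop}

Let $R=\widehat\OO_{X,x}$ and $L=L_x$. Suppose the proposition fails.
Then the completed local ring of $W^r_d(C)$ at $x$ has a quotient $R'$
which is a small extension of $R$. Let $\cL'$ be the corresponding line
bundle on $C\times\Spec R'$.

Since $J$ is nonsingular, $\Spec R\to J$ extends to
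$$\sigma'\colon\Spec R'\to J.$$
Let $\omega\in H^1(B,U\otimes x)$ be the obstruction to lifting $s$ to
$U\otimes\cP_{R'}$. Its image in the $i^{th}$ summand of $E$,
$$\omega_i\in H^1(B,E\otimes x)=H^1(Z,L),$$
is the obstruction to lifting the $i^{th}$ section from $R$ to the
bundle $\OO(1)\otimes\cP_{R'}$ on $Z\times\Spec R'$. On $C$, this
bundle and $\cL'$ agree over $R$, so they differ by a class
$v\in H^1(\OO_C)$. All the sections lift to $\cL'$. With the
appropriate sign for $v$, we conclude
\begin{equation}\label{key}
v\cdot s_i=\omega_i|_C\ \in H^1(C,L),\qquad i=0,\ldots,r.
\end{equation}
We will derive a contradiction from \eqref{key}.
\medskip

\noindent\textbf{Case} $\mathbf{r\ge2}$.
Consider the coboundary
$$\partial v\in H^2(Y,\OO(-C))=H^0(Y,K_Y+C)^*.$$
It maps to zero in $H^2(\OO_Y)$, so it annihilates $f\cdot H^0(K_Y)$.
The classes $\omega_i|_C$ extend to $Y$, so \eqref{key} gives
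$$s_i\cdot\partial v=0\ \in H^2(Y,L(-C)).$$
Thus $\partial v$ also annihilates $s_i\cdot H^0(K_Y+C-L)$. By Lemma
\ref{cut}(c), $\partial v=0$. Hence $v$ comes from
$H^1(\OO_Y)=H^1(\OO_B)$.

The extensions $\sigma'$ form a torsor under $H^1(\OO_B)$, so we can
choose $\sigma'$ with $v=0$. Then \eqref{key}, Lemma \ref{cut}(b) and
\eqref{enl} give $\omega=0$. By Lemma \ref{FM}(ii),
$$\epsilon\notin\m_xR'.$$
On the other hand, $v=0$ means that $\Spec R'\to\Pic^d(C)$ factors
through $\sigma'$. As $R'$ is a quotient of the completed local ring of
$\Pic^d(C)$, we have $\m_xR'=\m'$. This is a contradiction.
\medskip

\noindent\textbf{Case} $\mathbf{r=1}$.
Here $E=U\oplus U$, and
\begin{equation}\label{sym}
\Sym^2E=\Sym^2U\oplus(U\otimes U)\oplus\Sym^2U.
\end{equation}
We apply Lemma \ref{FM} to the sum map $X\times X\to J$. By the
K\"unneth formula, the associated bundle is $U\otimes U$, with section
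$s\otimes s$.

We first compare tangent spaces. Let $t=\dim T_xX$. The tangent space
of $\Phi$ is the antidiagonal in $T_xX\oplus T_xX$. Since $X$ is
curved,
$$\OO_\Phi=\C\oplus T_x^*X,$$
and exchanging the factors of $X\times X$ acts by $+1$ and $-1$ on the
two summands. The isomorphism of Lemma \ref{FM}(i) respects the
exchange. Therefore
$$h^0(\Sym^2U\otimes x^{\otimes2})=1,\qquad
h^0(U\otimes U\otimes x^{\otimes2})=1+t.$$
By \eqref{sym} and Lemma \ref{cut}(b), $h^0(C,L^2)=3+t$. The pencil
$|L|$ on $C$ is complete and base point free. By the base point free
pencil trick, the kernel of its Petri map is $H^0(K_C-2L)$. The tangent
space formula \cite[IV.4.2]{ACGH} and Riemann-Roch now give
$$\dim T_xW^1_d(C)=h^0(C,L^2)-3=t.$$
So $R'$ and $R$ have the same embedding dimension, and
\begin{equation}\label{square}
\epsilon\in(\m')^2.
\end{equation}

Next we eliminate $v$ from \eqref{key}. The class
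$s_1\omega_0-s_0\omega_1$ vanishes in $H^1(C,L^2)$, and hence in
$H^1(Z,L^2)$ by Lemma \ref{cut}(b). It lies in the middle summand of
\eqref{sym}, where its vanishing reads
\begin{equation}\label{wedge}
\omega\otimes s_x-s_x\otimes\omega=0\ \in
H^1(B,U\otimes U\otimes x^{\otimes2}).
\end{equation}

Let $S=R\,\widehat\otimes\,R$ be the completed local ring of
$X\times X$ at $(x,x)$. The kernel $I$ of
$R'\,\widehat\otimes\,R'\to S$ is minimally generated by
$\epsilon\otimes1$ and $1\otimes\epsilon$. Let $S'$ be the quotient of
$R'\,\widehat\otimes\,R'$ by the product of $I$ with the maximal ideal,
and by the element
$$\epsilon\otimes1+1\otimes\epsilon.$$
Then $S'\to S$ is a small extension. Its kernel is spanned by the image
$\overline\epsilon$ of $\epsilon\otimes1$, and the exchange of factors
sends $\overline\epsilon$ to $-\overline\epsilon$.

Map $\Spec S'$ to $J$ by the sum of two copies of $\sigma'$. Tensoring
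local lifts of $s$, we see that the obstruction to lifting $s\otimes s$
over $S'$ is exactly the class \eqref{wedge}. So $s\otimes s$ lifts. By
Lemma \ref{FM}(ii), $\overline\epsilon$ remains nonzero in
$$S'/\m_{2x}S',$$
which is therefore a small extension of $\OO_\Phi$. Let $\n$ be its
maximal ideal. Since $X$ is curved, $\n^2\subset\C\overline\epsilon$.
Equality holds by \eqref{square}. Hence $\n^3=0$ and
$\n/\n^2=T_x^*X$. The exchange acts by $-1$ on $\n/\n^2$, so it acts by
$+1$ on the quotient $\n^2$ of $\Sym^2(\n/\n^2)$. But it sends
$\overline\epsilon$ to $-\overline\epsilon$. This contradiction
completes the proof of Proposition \ref{inf}. \qed

\section{Non-existence of further linear series}

We now choose $H$ so that $\OO(1)$ and a fibre of $\pi$ have the same
degree on $C$.

\begin{prop}\label{points}
Suppose $r>\dim X$ and $F$ is semistable of slope $0\le\mu<\frac12$.
The choices in Section \ref{Scurve} can be made so that $C$ misses
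every $\Gamma_x$, and every line bundle on $C$ of degree at most $d$
with at least $r+1$ sections is $L_x|_C$ for some $x\in X$.
\end{prop}

\begin{proof}
The union $\Gamma$ of the $\Gamma_x$ is closed of codimension at least
$r+1-\dim X\ge2$. So $C$ can be chosen to miss it.

Let $\zeta$ be the class of $\OO(1)$ and $\varphi$ the class of a fibre
of $\pi$. Since $E$ is semistable, the nef cone of $Z$ is spanned by
$\varphi$ and $\xi=\zeta-\mu\varphi$, see \cite[Theorem 3.1]{Miy}. We
have
$$\xi^e=0,\qquad\xi^{e-1}\varphi=1,\qquad\varphi^2=0.$$
The rational class
$$h=\xi+\tau\varphi,\qquad\tau=\frac{1-\mu}{e-1},$$
is ample, and satisfies
\begin{equation}\label{deg}
(a\zeta+b\varphi)\cdot h^{e-1}=a+b,\qquad
(a\zeta+b\varphi)\cdot\varphi\cdot h^{e-2}=a.
\end{equation}
Take for $H$ a very ample multiple of $h$. Let $\Lambda$ consist of
$2\zeta$ and the finitely many integral classes $a\zeta+b\varphi$ with
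\begin{equation}\label{range}
0\le\tau a\le a+b\le1.
\end{equation}
Let $\delta$ be the intersection number $\zeta\cdot H$ on $Y$. Then
$d=k\delta$.
\medskip

\noindent\textbf{Divisors on the surface.}
Let $D$ be a divisor on $Y$ with $h^0(D)\ge2$ and $D\cdot H\le\delta$.
We claim $\OO(D)=L_x|_Y$ for some $x\in X$.

By Lemma \ref{cut}(a), $\OO(D)$ is the restriction of
$\OO(a)\otimes\pi^*M$ for a line bundle $M$ on $B$ of some degree $b$.
The class of $Y$ is a multiple of $h^{e-2}$, so \eqref{deg} gives
$a+b\le1$. Since $D$ is effective, it meets $\varphi$ and
$\xi=h-\tau\varphi$ nonnegatively. Hence \eqref{range} holds, and Lemma
\ref{cut}(b) yields
$$h^0(B,\Sym^aE\otimes M)\ge2.$$
In characteristic 0, $\Sym^aE$ is semistable of slope $a\mu$. So
$a\mu+b\ge0$, and
$$a(1-\mu)\le a+b\le1.$$
As $\mu<\frac12$, we find $a\le1$. If $a=0$, then $M$ has degree at
most 1 and two sections, which is impossible. So $a=1$ and
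$-\mu\le b\le0$. Then $M$ has degree 0, and lies in $X$ by \eqref{h0}
and \eqref{enl}. The claim is proved.
\medskip

\noindent\textbf{Line bundles on the curve.}
Let $N$ be a line bundle on $C$ of degree at most $d$ with
$h^0(N)\ge r+1$. Let $N_0\subset N$ be the subsheaf generated by global
sections. Choose two sections $u_0,u_1$ which generate $N_0$, and
define $G$ by
$$0\to G\to\OO_Y^{\oplus2}\xrightarrow{(u_0,u_1)}N_0\to0.$$
Then $G$ is a rank 2 bundle with $c_1=-C$ and $c_2=\deg N_0\le k\delta$.
All intersection numbers below are on $Y$. For large $k$,
$$c_1^2=k^2H^2>4c_2.$$
Bogomolov's theorem, see \cite{Laz}, then provides an exact sequence
$$0\to\OO(-D)\to G\to\mathcal I(D-C)\to0,$$
where $\mathcal I$ is the ideal of a finite subscheme and
\begin{equation}\label{bog}
(C-2D)\cdot H>0.
\end{equation}

The map $\OO(-D)\to\OO_Y^{\oplus2}$ is a nonzero pair $(t_0,t_1)$ of
sections of $\OO(D)$. By \eqref{bog}, $D-C$ is not effective, so the
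pair is nonzero on $C$. It satisfies $t_0u_0+t_1u_1=0$ there. Since
$u_0$ and $u_1$ have no common zero,
$$(t_0,t_1)|_C=\lambda\cdot(u_1,-u_0)$$
for a nonzero map $\lambda\colon N_0\to\OO_C(D)$. In particular, $t_0$
and $t_1$ are linearly independent.

Let $n=D\cdot H$. From $c_2\ge D\cdot(C-D)$ and the Hodge index
theorem,
$$k\delta\ \ge\ kn-\frac{n^2}{H^2}\,.$$
By \eqref{bog}, $n<kH^2/2$, and the right side is increasing in $n$ in
this range. If $n\ge\delta+1$, we would obtain
$k\le(\delta+1)^2/H^2$, which is false for large $k$. Hence
$n\le\delta$. By the claim, $\OO(D)=L_x|_Y$ for some $x\in X$.

The bundle $L_x|_C$ is globally generated and has exactly $r+1$
sections. Its subsheaf $\lambda(N_0)$ has at least $r+1$ sections, so
$\lambda$ is an isomorphism. Then $N_0$ has degree $d$, and
$N=N_0=L_x|_C$.
\end{proof}

\section{Embedding in Jacobians}

Every abelian variety $A$ is a proper abelian subvariety of $\Pic^0(B)$
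for some curve $B$ of genus at least 2. Indeed, let $A'$ be the product
of $A$ with an abelian surface, and let $B$ be a nonsingular complete
intersection curve in the dual of $A'$. The Lefschetz theorem shows
that $A'\to\Pic^0(B)$ is injective. Such an inclusion does not affect
curvedness. It remains to find curved embeddings.

\begin{lemma}\label{curved}
\emph{(i)} Every finite scheme has a closed embedding in an abelian
variety which is curved at all of its points.

\emph{(ii)} Let $x_0$ be a closed point of a scheme $X_0$ of finite
type over $\C$. There is a closed subscheme $X$ of an abelian variety,
curved at $0\in X$, and an \'etale map from a neighbourhood of $0$ in
$X$ to $X_0$ taking $0$ to $x_0$.
\end{lemma}

\begin{proof}
In characteristic 0, an abelian variety has formal coordinates in which
the group law is addition. Translate them to a point $x\in X$. Suppose
some of the coordinates $z_j$ generate the maximal ideal $\m$ of
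$\widehat\OO_{X,x}$, and others $y_{jl}$ satisfy
\begin{equation}\label{graph}
y_{jl}\equiv z_jz_l\mod\m^3\qquad\text{for all }j\le l.
\end{equation}
Let $\n$ be the maximal ideal of the completed local ring of $\Phi$ at
$(x,x)$. On $\Phi$, the coordinates from the second factor are the
negatives of those from the first. So the $z_j$ generate $\n$. Adding
the two copies of \eqref{graph} gives $2z_jz_l\in\n^3$. By Nakayama's
lemma, $\n^2=0$.

(i) In an abelian variety of large dimension, choose one point $x_i$
for each connected component of $X$, so that $x_j+x_l=2x_i$ only when
$j=l=i$. Embed the $i^{th}$ component at $x_i$ by generators of its
maximal ideal and their pairwise products. Then \eqref{graph} holds at
each point.

(ii) Let $\overline X\subset\PP^N$ be a projective closure of an affine
neighbourhood of $x_0$. Choose an abelian variety $A_1$ of dimension
$N$ and a finite map $A_1\to\PP^N$ which is \'etale at $0$ and takes
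$0$ to $x_0$. Let $X_1$ be the preimage of $\overline X$.

Let $A_2$ be an abelian variety of dimension $n>N^2$. Take additive
coordinates $z_1,\ldots,z_N$ on $A_1$ and $y_1,\ldots,y_n$ on $A_2$.
Let $q_1,\ldots,q_n$ list the products $z_jz_l$, padded with zeros.
Choose sections $f_1,\ldots,f_n$ of a sufficiently ample line bundle on
$A_1\times A_2$ which are general subject to having 2-jets $y_i-q_i$ at
$0$, in a fixed local trivialisation. Define
$$X=(X_1\times A_2)\cap\{f_1=\cdots=f_n=0\}.$$
The projection $X\to X_1$ is \'etale at $0$, and \eqref{graph} holds.

Finally, we check that no $a\ne0$ has both $a$ and $-a$ in $X$. The
general $f_i$ do not vanish at the nonzero 2-torsion points. For any
other $a\neq0$, vanishing at $a$ and $-a$ imposes $2n$ conditions on the
$f_i$, while $a$ moves in a family of dimension $N+n<2n$. So $\Phi$ is
supported at $(0,0)$.
\end{proof}

\begin{thm}\label{global}
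A nonempty scheme $X$ over $\C$ is isomorphic to $W^r_d(C)$ for some
nonsingular connected projective curve $C$ and some $r,d$ if and only
if it is a closed subscheme of an abelian variety. In that case, for
every $r>\dim X$ there are $C$ and $d$ with
$$W^r_d(C)\cong X,\qquad W^r_{d-1}(C)=\emptyset.$$
In particular, every nonempty finite scheme is $W^1_d(C)$ for a curve
$C$ of gonality $d$.
\end{thm}

\begin{proof}
Only the existence of $C$ needs proof. If $r\ge2$, embed $X$ as a
proper closed subscheme of a Jacobian, and take the enlargement $F$ of
Lemma \ref{ss} with $m>2g$.

If $r=1$, then $X$ is finite. A reduced point is $W^1_2$ of a
hyperelliptic curve. Otherwise, use the curved embedding of Lemma
\ref{curved}(i), and take $F=U$, which is semistable of slope 0.

In both cases, construct $C$ by Proposition \ref{points}. Then
$W^r_{d-1}(C)$ is empty and the closed immersion \eqref{incl} is
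surjective. It is an isomorphism by Proposition \ref{inf}.
\end{proof}

\begin{thm}\label{local}
Let $r\ge1$, and let $x_0$ be a closed point of a scheme $X_0$ of
finite type over $\C$. There is a nonsingular connected projective
curve $C$ with a globally generated line bundle $L$, of some degree $d$
and with exactly $r+1$ sections, such that a neighbourhood of $L$ in
$W^r_d(C)$ has an \'etale map to $X_0$ taking $L$ to $x_0$.
\end{thm}

\begin{proof}
Take $X$ from Lemma \ref{curved}(ii) and embed it in a Jacobian. If
$r=1$ and $X$ is a reduced point, a hyperelliptic curve again suffices.
Otherwise, apply Section \ref{Scurve} with $F=U$ and $\Gamma=\Gamma_0$.
The bundle $L=L_0|_C$ has the required properties by Proposition
\ref{inf}.
\end{proof}

We end with the bound on $r$ in Theorem \ref{global}. The schemes
$W^0_d(C)$ are reduced and irreducible, so $r=1$ is optimal for finite
schemes. In higher dimensions, suppose $X=W^r_d(C)$ is an abelian
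variety with $\dim X\ge r+1$. Fulton, Harris and Lazarsfeld \cite{FHL}
proved that $W^r_{d-1}(C)$ is then nonempty. So $X$ contains a
translate of $C$, and must be the whole Jacobian. Therefore an abelian
variety which is not a Jacobian requires $r\ge\dim X$. We do not
determine which positive dimensional schemes occur with $r=\dim X$.

\end{document}
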